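\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ox}{\otimes}
\newcommand{\db}{\bar{\partial}}
\newcommand{\Prob}{\operatorname{Prob}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\centerline{\Large\bf SYMPLECTIC SUBMANIFOLDS}
\bigskip
\centerline{\Large\bf WITH PRESCRIBED CONCAVE BOUNDARY}
\vskip 1cm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\sc Abstract}
{\small We show that the symplectic submanifolds of Donaldson type in a
symplectic manifold with contact boundary can be prescribed along the concave
part of the boundary, and that they still satisfy a Lefschetz hyperplane
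theorem. In codimension two the only obstruction is homological, which answers
a question of Etnyre and Golla on symplectic hats. We deduce that every
Liouville domain in a closed symplectic manifold lies in the complement of a
symplectic hypersurface, and that Fermat links are cofinal among the
codimension two contact submanifolds of the standard sphere.}

\section{Introduction.}

Donaldson \cite{Do96} and Auroux \cite{Au97} obtained symplectic submanifolds
of closed symplectic manifolds as zero sets of approximately holomorphic
sections of bundles $E\ox L^{\ox k}$. Ibort, Mart\'{\i}nez Torres and Presas
\cite{IMP00} did the same for contact manifolds. Presas \cite{Pr00} then treated
symplectic manifolds with contact boundary, producing symplectic submanifolds
whose boundary is contact. Mohsen's transversality theorem along real
hypersurfaces \cite{Mo13} gives another route to such submanifolds. In these
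constructions the boundary of the submanifold cannot be chosen: it changes with
$k$, and its volume tends to infinity. Our purpose is to show that on the
concave components it can be fixed in advance.

Throughout, $(M,\omega)$ is a compact symplectic manifold of dimension
$2n+2\geq4$, and $\alpha$ is a contact form on $\partial M$ with
$d\alpha=\omega|_{T\partial M}$. We write $D=\ker\alpha$ and
$\partial M=C_0\sqcup C_1$. The components of $C_0$ are concave, those of $C_1$
may be convex or concave, and either set may be empty. The pair $(\omega,\alpha)$
defines a class $[\omega,\alpha]\in H^2(M,C_0;\R)$, on which no integrality
condition is imposed. For $c\in H^2(M,C_0;\Z)$, let $L_c$ be the line bundle,
trivialized over $C_0$, with relative Chern class $c$. An \emph{equation} of a
contact submanifold is a transverse section of a complex vector bundle which cuts
it out and induces a compatible complex structure on its normal bundle
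(Definition \ref{equation}). We prove the following.

\begin{theorem}\label{main}
Let $E\to M$ be a complex vector bundle of rank $r$, $1\leq r\leq n$. Let
$\Gamma\subset C_0$ be a closed contact submanifold, possibly empty, with an
equation $f$ in $E|_{C_0}$. There are a neighborhood $\mathcal U$ of
$[\omega,\alpha]$ and a number $k_0>0$ such that, whenever $k\geq k_0$ and
$c\in H^2(M,C_0;\Z)$ satisfy $2\pi c/k\in\mathcal U$, the section $f$ extends to
a transverse section of $E\ox L_c$ whose zero set $W$ has these properties.
\begin{enumerate}
\item $W$ is symplectic, transverse to $\partial M$, and Poincar\'e dual to
$c_r(E\ox L_c)$.
\item $W\cap C_0=\Gamma$, and $W$ is tangent to the Liouville field near $C_0$.
\item $W\cap C_1$ is a contact submanifold of $C_1$.
\item The pair $(M,W\cup C_1)$ is $(n-r+1)$-connected and the pair
$(C_1,W\cap C_1)$ is $(n-r)$-connected. In particular
$H_p(W,W\cap C_1)\to H_p(M,C_1)$ is bijective for $p\leq n-r$ and surjective for
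$p=n-r+1$.
\end{enumerate}
\end{theorem}

Admissible classes $c$ exist for every large $k$, since the integral classes
span a lattice. The case $C_0=\emptyset$, $c=k\,c_1(L)$, with $L$ a prequantum
bundle, gives Theorem 1.1 of \cite{Pr00}. The homological range in (4) is one
degree better than in that statement; it is the range discussed in Section 4 of
\cite{Pr00}. The essential new point is (2). It has no analogue at convex
components, since a transverse link bounding a symplectic surface in $B^4$ is
quasipositive \cite{BO01}.

Etnyre and Golla \cite{EG20} note that in codimension greater than two one can
also attack extension problems with Gromov's $h$-principle. In codimension two
this is not possible, and there Theorem \ref{main} gives a complete answer.

\begin{corollary}\label{hats}
A closed contact submanifold $\Gamma\subset C_0$ of codimension two is the
intersection with $C_0$ of a symplectic hypersurface satisfying {\rm(2)--(4)} if
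and only if $[\Gamma]=0$ in $H_{2n-1}(M,C_1;\Z)$.
\end{corollary}

Here a symplectic hypersurface is a compact, properly embedded symplectic
submanifold of real codimension two. When $C_1=\emptyset$, the manifold $M$ is
called a cap and $W$ a \emph{hat} for $\Gamma$. Etnyre and Golla, working in
codimension two, asked whether a contact submanifold has a hat in a given cap as
soon as it is null-homologous there \cite[Question 1.2]{EG20}. They proved this
for the complement of a Darboux ball in $\mathbb{CP}^2$, and for links of
isolated complete intersection singularities in the corresponding caps of higher
dimension. Corollary \ref{hats} proves it for all caps in all dimensions.

\begin{corollary}\label{closed}
Let $(X,\omega)$ be a closed symplectic manifold of dimension at least four, and
$U\subset X$ a compact domain with convex contact type boundary.
\begin{enumerate}
\item[(a)] Let $W_0\subset U$ be a symplectic hypersurface, tangent to the
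Liouville field near $\partial U$, whose dual class in $H^2(U;\Z)$ extends to
$X$. Then $W_0=\Sigma\cap U$ for a closed symplectic hypersurface
$\Sigma\subset X$.
\item[(b)] Suppose that $U$ is a Liouville domain and that $e\in H^2(X;\Z)$
lifts $[\omega]/2\pi$. For every large integer $k$ with $ke|_U=0$, and every
$x\in X\setminus U$, there is a closed symplectic hypersurface dual to $ke$ which
contains $x$ and misses $U$.
\end{enumerate}
\end{corollary}

In (b) the class $e|_U$ is torsion, and the condition $ke|_U=0$ is necessary.
Auroux, Gayet and Mohsen \cite{AGM01} found hypersurfaces missing an isotropic
submanifold. Mark and Tosun \cite[Theorem 1.12]{MT25} found hypersurfaces missing
a Weinstein domain after it has been contracted by the Liouville flow. They left
open whether the contraction is needed and whether Liouville domains can be
allowed. Part (b) settles both points.

Torus links are cofinal for symplectic cobordism of transverse links in $S^3$,
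and \cite[Section 1.3]{EG20} points out the lack of such a statement in higher
dimensions. We obtain one in codimension two.

\begin{corollary}\label{fermat}
Let $\Gamma$ be a closed codimension two contact submanifold of the standard
$S^{2n+1}$, and let $0<\varrho<1$. For all large $d$, the shell
$\{\varrho\leq|z|\leq1\}\subset\C^{n+1}$ contains a symplectic hypersurface which
is the cone over $\Gamma$ near the inner sphere, and whose outer boundary is
isotopic through contact submanifolds to the link of $z_0^d+\dots+z_n^d=0$.
\end{corollary}

One cannot expect to prove Theorem \ref{main} with bounded approximately
holomorphic sections. Indeed, it is observed in \cite{MT25} that Donaldson's
hypersurfaces, being connected, have to meet certain Liouville domains. We use
instead a sum $u+\sigma$. The section $u$ is $f$ times a holomorphic section of
$L_c$ which is exponentially large at $C_0$ and exponentially small beyond a
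hypersurface parallel to $C_0$. The section $\sigma$ is a sum of Donaldson's peak
sections centered beyond that hypersurface. Repelling zeros with a dominant
section is an idea of \cite{AGM01}, and exponential weights of this kind are
familiar in the integrable case \cite{DS95,GP17}.

The difficulty lies in the layer where $u$ and $\sigma$ are comparable, because
$u$ varies at scale $k^{-1}$ and $\sigma$ at scale $k^{-1/2}$. We deal with it by
choosing the coefficients of $\sigma$ at random and applying the Lov\'asz local
lemma. A probabilistic approach to estimated transversality was proposed by
Shiffman and Zelditch \cite{SZ02}. Ours yields only transversality of size
$k^{-1/10}$, which is weaker than Donaldson's but is enough here.

Section \ref{defs} reduces parts (1)--(3) of Theorem \ref{main} to a
transversality statement, which is proved in Section \ref{transv}. Section
\ref{topol} contains the proofs of part (4) and of the corollaries.

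\section{Definitions and reduction of the problem.}\label{defs}

\subsection{Contact submanifolds and their equations.}
A submanifold $\Gamma\subset C_0$ is contact if $\alpha$ restricts to a contact
form on it. Then $TC_0|_\Gamma=T\Gamma\oplus N$, where $N$ is the
$d\alpha$-orthogonal of $T\Gamma\cap D$ in $D$.

\begin{definition}\label{equation}
An equation of $\Gamma$ is a section $f$ of $E|_{C_0}$, transverse to zero and
with zero set $\Gamma$, such that the complex structure induced on $N$ by the
isomorphism $df:N\to E|_\Gamma$ is compatible with $d\alpha$.
\end{definition}

It is enough that this complex structure be homotopic to a compatible one. The
homotopy is then induced by a path of real automorphisms of $E|_\Gamma$ starting
at the identity, and we can use the path to modify $f$ in a tubular neighborhood
of $\Gamma$. For $r=1$ it therefore suffices that $df$ preserve orientations.

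The Liouville flow gives a collar of $C_0$ with coordinates $(t,y)$, $t\geq1$,
$y\in C_0$, in which $\omega=d\lambda$ and $\lambda=t\alpha$.

\begin{lemma}\label{reeb}
In proving Theorem \ref{main} we may assume that the Reeb field $R$ of $\alpha$
is tangent to $\Gamma$.
\end{lemma}
\begin{proof}
Let $R_\Gamma$ be the Reeb field of $\alpha|_\Gamma$. Choose a function $q$ on
$C_0$, $C^0$-close to $1$, with $q=1$ on $\Gamma$ and $dq(v)=d\alpha(R_\Gamma,v)$
for $v\in N$. Then $d(q\alpha)(R_\Gamma,\cdot)$ vanishes on $T\Gamma$ and on $N$,
so the Reeb field of $q\alpha$ is tangent to $\Gamma$. Multiply $q$ by a constant
slightly larger than $1$, so that the graph $t=q(y)$ lies inside the collar. Now
remove the region $t<q(y)$. The new boundary has contact form $q\alpha$, and $f$
is still an equation. A solution in the smaller manifold extends over the
removed region by the cylinder over $\Gamma$.
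\end{proof}

\subsection{Almost-complex structures and line bundles.}
Fix a small $\delta>0$ and put $K=[1,1+4\delta]\times C_0$ and $t_0=1+\delta$.
Choose a $d\alpha$-compatible complex structure on $D|_{C_0}$ which, along
$\Gamma$, preserves $T\Gamma\cap D$ and $N$ and makes $df|_N$ complex linear.
Extend it to $K$, independently of $t$, by $J(t\partial_t)=R$. Then extend it to
any $\omega$-compatible $J$ on $M$ preserving $D$ along $C_1$. Give $E$ a
hermitian metric and a unitary connection which over $K$ are pulled back from
$C_0$, and regard $f$ as a section over $K$ independent of $t$.

Take closed $2$-forms $\beta_i$ which vanish on $K$ and represent a basis of
$H^2(M,C_0;\R)$, and put $\omega_b=\omega+\sum b_i\beta_i$. For $b$ in a small
closed ball there is a smooth family of $\omega_b$-compatible structures $J_b$
which equal $J$ for $b=0$, equal $J$ on $K$, and preserve $D$ along $C_1$. To get
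it, apply polar decomposition to a family of metrics making $D|_{C_1}$ orthogonal
to its $\omega_b$-complement. Shrink the ball so that
\begin{equation}\label{tame}
\omega(v,J_bv)\geq\tfrac12\,\omega_b(v,J_bv),
\end{equation}
and let $\mathcal U$ be the set of the corresponding classes $[\omega_b,\alpha]$.

Suppose that $2\pi c=k[\omega_b,\alpha]$ in real cohomology. Then $L=L_c$ has a
unitary connection of curvature $-ik\omega_b$ which is $d-ik\lambda$ over $K$.
Indeed, the curvature of any unitary extension of $d-ik\lambda$ differs from
$-ik\omega_b$ by a form whose class in $H^2(M,K;i\R)$ is zero, and such a form has
a primitive vanishing on $K$.

From now on we write $J$ for $J_b$, and split $\nabla=\partial+\db$ accordingly.
\emph{Norms and distances $d_k$ refer to the metric
$g_k=k\,\omega_b(\cdot,J\cdot)$.} A constant is uniform if it does not depend on
$k$, $b$, $c$ or the point considered. The symbols $\lesssim$ and $O(\cdot)$
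involve only uniform constants, and $k$ is always assumed large.

\subsection{Bounded sections and the boundary section.}
The next definition is a variant of those in \cite{Do96,Au97}, phrased with the
modulus of surjectivity as in \cite{Mo13}. For a linear map $T$ between euclidean
spaces, put $\nu(T)=\min_{|v|=1}|T^*v|$. The function $\nu$ is $1$-Lipschitz and
does not increase when $T$ is restricted to a subspace. If $\nu(T)>0$, then $T$
has a right inverse of norm $1/\nu(T)$. Also $\nu(GT)\leq|G|\,\nu(T)$ for every
automorphism $G$ of the target.

\begin{definition}
A section $\sigma$ of $E\ox L$ has bound $A$ if
$$|\sigma|,\ |\nabla\sigma|,\ |\nabla^2\sigma|\leq A,\qquad
|\db\sigma|,\ |\nabla\db\sigma|\leq Ak^{-1/2}.$$
A section $s$ is $\eta$-transverse at $x$ along a complex subspace
$V\subset T_xM$ if
$$m_V(s,x):=\max\{|s(x)|,\ \nu(\partial s(x)|_V)\}\geq\eta.$$
We omit $V$ when $V=T_xM$.
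\end{definition}

Let $\zeta$ be the section $e^{-k(t-t_0)}$ of $L|_K$, and let $\rho=|\zeta|$.
Since $dt\circ J=-\lambda$, the form $\vartheta=\sqrt{k/t}\,(dt+i\lambda)$ has
type $(1,0)$. It has norm $1$ and kernel $D$. We have
\begin{equation}\label{zeta}
\nabla\zeta=-k(dt+i\lambda)\,\zeta=-\sqrt{kt}\,\vartheta\,\zeta,
\qquad\text{so}\quad\db\zeta=0.
\end{equation}
Fix a cut-off function $\chi(t)$ equal to $1$ for $t\leq1+2\delta$ and to $0$ for
$t\geq1+3\delta$. Define
$$u=\chi\,f\ox\zeta,\qquad K'=\{x\in K:\rho(x)\geq k^{-2}\}.$$
Concavity is used here: $\rho$ decreases towards the interior of $M$, so cutting
off is harmless. More precisely, $\chi=1$ on $K'$, and
\begin{equation}\label{tail}
|\nabla^ju|\lesssim k^{j/2}k^{-2}\leq k^{-1}\quad(j=0,1,2)\quad
\text{on }M\setminus K'.
\end{equation}

\begin{lemma}\label{basic}
On $K$ we have
\begin{equation}\label{fbounds}
|\nabla f|\lesssim k^{-1/2},\qquad|\db f|\lesssim k^{-1/2}|f|,\qquad
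|\nabla\db f|\lesssim k^{-1}.
\end{equation}
If $\sigma'$ has a uniform bound and $s=u+\sigma'$, then
\begin{align}
|\db s|&\lesssim k^{-1/2}(1+|s|)&&\text{on }M,\label{dbar}\\
k^{-1/2}\rho&\lesssim1+|s|+\nu(\partial s)&&\text{on }K'.\label{rho}
\end{align}
\end{lemma}
\begin{proof}
The first and third bounds in \eqref{fbounds} come from rescaling. By Lemma
\ref{reeb} the cylinder $Z=[1,1+4\delta]\times\Gamma$ is $J$-invariant. Along $Z$
the derivative $\nabla f$ vanishes on $TZ$ and is complex linear on $N$, so
$\db f=0$ on $Z$. As $f$ vanishes transversally on $Z$ and nowhere else, the
second bound follows.

By \eqref{zeta} we get $|\db u|\lesssim k^{-1/2}|u|$ on $K'$. Together with
\eqref{tail} and $|u|\lesssim1+|s|$, this proves \eqref{dbar}.

Since $\partial f|_D$ is onto along $Z$, there is a uniform $\kappa>0$ such that
$\nu(\partial f|_D)\geq\kappa k^{-1/2}$ wherever $|f|\leq\kappa$. At such points of
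$K'$, using $\nabla\zeta|_D=0$, we find
$$\nu(\partial s)\geq\nu(\partial s|_D)\geq\kappa k^{-1/2}\rho-O(1).$$
At the other points of $K'$ we have $\rho\leq|u|/\kappa\lesssim1+|s|$. This
proves \eqref{rho}.
\end{proof}

\subsection{Construction of the submanifolds.}\label{construction}
For the rest of the paper, $\eta=k^{-1/10}$. The transversality statement that we
need is the following.

\begin{proposition}\label{mainprop}
Fix $A,\epsilon>0$. For $k$ large, and for every section $\tau$ of $E\ox L$ with
bound $A$ which vanishes on $K$, there is a section $\sigma$ with bound
$\epsilon$, vanishing near $C_0$, such that $s=u+\tau+\sigma$ is
$\eta$-transverse at all points of $M$ and $\eta$-transverse along $D$ at all
points of $C_1$.
\end{proposition}

The section $\tau$ will only be needed for Corollary \ref{fermat}.

\begin{proof}[Proof of parts (1)--(3) of Theorem \ref{main}]
Take $s$ from Proposition \ref{mainprop} with $\tau=0$, and let $W$ be its zero
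set. Near $C_0$ the section $s$ is a positive multiple of $f$. This gives (2), and
a positive multiple of $s$ extends $f$.

Let $x\in W$, and let $V$ be $T_xM$ or, if $x\in C_1$, either $T_xM$ or $D_x$. By
\eqref{dbar}, $\nu(\nabla s|_V)\geq\eta/2$. If $v\in\ker\nabla s|_V$ is a unit
vector, then $|\nabla s(Jv)|=2|\db s(v)|\lesssim k^{-1/2}$. So there is
$v'\in\ker\nabla s|_V$ with $|v'-Jv|\lesssim k^{-1/2}/\eta$, and \eqref{tame}
gives $\omega(v,v')>0$. Thus $\nabla s|_V$ is onto and its kernel is
$\omega$-symplectic. The kernel is close to a complex subspace, so its symplectic
orientation is its orientation as a kernel.

For $V=T_xM$ this shows that $W$ is symplectic and dual to $c_r(E\ox L)$. For
$V=D_x$ it shows that $W$ is transverse to $C_1$, that $W\cap C_1$ is transverse
to $D$, and that $d\alpha$ is nondegenerate on $T(W\cap C_1)\cap D$.
\end{proof}

\section{Achieving transversality across the transition layer.}\label{transv}

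This section proves Proposition \ref{mainprop}. Uniform constants may now depend
on $A$ and $\epsilon$.

\subsection{Localized sections.}
We recall the peak sections of \cite{Do96,Au97}. Extend $M$ and all the data
slightly beyond the boundary, so that small balls around every point of $M$ make
sense.

\begin{lemma}\label{peak}
For each $p\in M$ there are sections $\sigma_{p,a}$ of $E\ox L$, depending
linearly on $a\in(\C^r)^{n+2}$ and supported within distance $\log k$ of $p$, with
the following properties.
\begin{enumerate}
\item At a point $x$, the section $\sigma_{p,a}$ has bound
$O(|a|e^{-d_k(p,x)^2/5})$.
\item If $d_k(p,x)\leq2$, the map
$a\mapsto(\sigma_{p,a}(x),\partial\sigma_{p,a}(x))$ is an isomorphism onto
$(E\ox L)_x\oplus\operatorname{Hom}_\C(T_xM,(E\ox L)_x)$. It is uniformly bounded,
and so is its inverse.
\end{enumerate}
\end{lemma}
\begin{proof}
Take normal coordinates $z\in\C^{n+1}$ for $g_k$, unitary at $p$, and trivialize
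$E\ox L$ by radial parallel transport. On $|z|\leq\log k$, the tensors $g_k$, $J$
and $k\omega_b$ differ from the standard ones by $O(k^{-1/2}(1+|z|))$, together
with their derivatives of any fixed order. The connection form is obtained by
integrating the curvature along rays. So it differs from
$\frac14\sum(z_jd\bar z_j-\bar z_jdz_j)$ by $O(k^{-1/2}(1+|z|)^2)$ in the same
sense. Put $a(z)=a_0+\sum_{j=1}^{n+1}a_jz_j$ and
$$\sigma_{p,a}=\chi_0(|z|/\log k)\,a(z)\,e^{-|z|^2/4},$$
where $\chi_0=1$ on $[0,\frac12]$ and $\chi_0=0$ on $[1,\infty)$.

In the standard model $a(z)e^{-|z|^2/4}$ is holomorphic. Where the cut-off is not
constant, any fixed polynomial in $|z|$ times $e^{-|z|^2/20}$ is less than
$k^{-1/2}$. This gives (1). Up to an error $O(k^{-1/2})$, the map in (2) is
$$a\mapsto e^{-|z|^2/4}\Big(a(z),\ \sum_j\big(a_j-\tfrac12\bar z_ja(z)\big)dz_j\Big),$$
which is uniformly invertible for $|z|\leq2$.
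\end{proof}

Let $M_0$ be the complement in $M$ of the region $t<t_0$ of the collar, and let
$S$ be a maximal $1$-separated subset of $M_0$. A ball of radius
$\ell\leq3\log k$ contains $O((1+\ell)^{2n+2})$ points of $S$. Hence there is a
uniform $\epsilon_1>0$ such that
$$\sigma=\sum_{p\in S}\sigma_{p,a_p}$$
has bound $\epsilon$ whenever all $|a_p|\leq\epsilon_1$. This section vanishes
near $C_0$. \emph{We choose the $a_p$ independently and uniformly in the ball of
radius $\epsilon_1$}, and write $\sigma'=\tau+\sigma$ and $s=u+\sigma'$. Let
$B_p$ be the set of points of $M$ at distance at most $2$ from $p$.

\subsection{Some results of probability theory.}
We shall use the local lemma of Erd\H{o}s and Lov\'asz \cite{EL75} in its
symmetric form.

\begin{lemma}[{\cite[Corollary 5.1.2]{AS00}}]\label{LLL}
Consider finitely many events, each of probability at most $\mathsf p$. Suppose
that each is mutually independent of a family containing all the others but at
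most $\Delta$. If $e\,\mathsf p\,(\Delta+1)\leq1$, then with positive probability
none of the events occurs.
\end{lemma}

The other ingredient is an estimate at a single point. It matters that no bound
is assumed on the section $s_0$ below.

\begin{lemma}\label{ball}
Let $p\in S$ and $x\in B_p$, and let $V\subset T_xM$ be a complex subspace of
dimension $l\geq r$. For every non-random section $s_0$ and every $0<\mu\leq1$,
$$\Prob\big(m_V(s_0+\sigma,x)\leq\mu\big)\lesssim\mu^{2l+2},$$
with a constant independent of $s_0$.
\end{lemma}
\begin{proof}
Fix all coefficients other than $a_p$. In unitary bases, let
$(v,T)\in\C^r\times\operatorname{Hom}(\C^l,\C^r)$ represent the values of
$s_0+\sigma$ and $\partial(s_0+\sigma)|_V$ at $x$. By Lemma \ref{peak}(2), the pair
$(v,T)$ has a uniformly bounded density, supported in a ball of uniform radius
whose center is arbitrary.

If $\nu(T)\leq\mu$, then some combination of the rows of $T$, with a unit vector
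of coefficients, has norm at most $\mu$. So one of the rows lies within
$\sqrt r\,\mu$ of the span of the other $r-1$. Once the other rows are fixed, this
confines that row to a set of volume $O(\mu^{2(l-r+1)})$. The condition
$|v|\leq\mu$ confines $v$ to a set of volume $O(\mu^{2r})$. Fubini's theorem gives
the result.
\end{proof}

\subsection{The local estimate.}
By \eqref{rho} there is a uniform constant $A_1$, independent of the $a_p$, such
that every point of $K'$ where $s$ fails to be $\eta$-transverse lies in
$$\Lambda=\{x\in K:\ k^{-2}\leq\rho\leq A_1k^{1/2},\ |u|\leq A_1\}.$$
We call $\Lambda$ the transition layer. It is not random. On it
$|t-t_0|\lesssim k^{-1}\log k$, so it lies within distance $O(k^{-1/2}\log k)$ of
the hypersurface $t=t_0$. In particular the sets $B_p$, $p\in S$, cover
$M_0\cup\Lambda$. Since $M\setminus K'\subset M_0$, they contain all the points
where transversality can fail.

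Let $\mathcal B_p$ be the event that $m(s,x)<\eta$ for some $x\in B_p$, or that
$m_D(s,x)<\eta$ for some $x\in B_p\cap C_1$.

\begin{proposition}\label{local}
$\Prob(\mathcal B_p)\lesssim\eta(\log k)^2$.
\end{proposition}

The main step is to reduce the layer to a controlled number of test points.

\begin{lemma}\label{test}
There is a non-random set $F\subset B_p\cap\Lambda$, with
$O(\eta^{-(2n+3)}(\log k)^2)$ elements, such that if $m(s,x)<\eta$ for some
$x\in B_p\cap\Lambda$, then $m(s,x')\lesssim\eta$ for some $x'\in F$.
\end{lemma}
\begin{proof}
We may assume that $B_p$ meets $\Lambda$, so that $B_p\subset K$.

\emph{Trivializations.} Trivialize $L|_{B_p}$ by radial parallel transport from
$p$. Trivialize $E$ and $D$ by unitary frames taken from a fixed finite family of
local frames on $C_0$. Rescale the frame of $D$ by $(kt)^{-1/2}$ and add
$(t/k)^{1/2}\partial_t$, to get a unitary frame of $TM$. All connection forms are
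uniformly bounded in these frames. Therefore $\sigma'$, $\partial\sigma'$ and
$k^{1/2}\partial f$ become uniformly bounded and uniformly Lipschitz functions.
Moreover $f$ becomes a $\C^r$-valued function of $y$, and $\vartheta$ a constant
covector. The section $\zeta$ becomes a complex function of modulus $\rho$. Its
argument oscillates rapidly, and we treat its value as an independent parameter.
By \eqref{zeta}, on $B_p\cap\Lambda$,
\begin{equation}\label{split}
\partial s=T-w\ox\vartheta,\qquad T=\zeta\,\partial f+\partial\sigma',\qquad
w=\sqrt{kt}\,u.
\end{equation}
Here $|T|\lesssim1$, but $w$ may be large.

\emph{Subdivision.} Let $Y\subset C_0$ be the projection of $B_p$. We claim that
$Y$ can be divided into $O(\eta^{-(2n+1)}\log k)$ pieces such that, for $y,y'$ in
the same piece,
\begin{equation}\label{piece}
d_k(y,y')\lesssim\eta,\qquad|f(y)-f(y')|\lesssim\eta\,(|f(y)|+k^{-1}).
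\end{equation}
If $|f|\geq k^{-1/2}$ on $Y$, then pieces of diameter $\eta$ will do, by
\eqref{fbounds}. Otherwise $Y$ is at bounded distance from $\Gamma$. It then lies
in one of finitely many fixed charts $(y_1,y_2)\in\R^{2n+1-2r}\times\C^r$ of $C_0$
in which $y_2=f(y)$. In this chart $Y$ has euclidean diameter $O(k^{-1/2})$, and
$|y_2|\lesssim k^{-1/2}$ on it. Divide the range of $y_1$ into
$O(\eta^{-(2n+1-2r)})$ cubes of side $\eta k^{-1/2}$. Divide the range of $y_2$
into the ball $|y_2|\leq\eta k^{-1}$ and $O(\log k)$ dyadic shells
$\ell<|y_2|\leq2\ell$. Divide each such shell into $O(\eta^{-2r})$ sets of
diameter $\eta\ell$. The products of these sets satisfy \eqref{piece}, which
proves the claim.

Using dyadic shells again, divide the annulus $k^{-2}\leq|\zeta|\leq A_1k^{1/2}$
of $\C$ into $O(\eta^{-2}\log k)$ pieces on each of which
$|\zeta-\zeta'|\leq\eta|\zeta|$. Put two points of $B_p\cap\Lambda$ in the same
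cell if their values of $y$ lie in the same piece, and so do their values of
$\zeta$. Let $F$ consist of one point from each nonempty cell. It has the
required size.

\emph{Comparison within a cell.} Let $x,x'$ lie in the same cell, with
$m(s,x)<\eta$. Write $u,w,T$ for the values at $x$ and $u',w',T'$ for those at
$x'$. Since the layer is thin, $d_k(x,x')\lesssim\eta$. From \eqref{piece} and
$\rho\lesssim k^{1/2}$ we get $|u-u'|\lesssim\eta(|u|+k^{-1/2})$. Consequently
$$|s(x')|\lesssim\eta,\qquad|T-T'|\lesssim\eta,\qquad
|w-w'|\lesssim\eta(1+|w|).$$
If $|w|\leq1$, then \eqref{split} gives $\partial s(x')=\partial s(x)+O(\eta)$. If
$|w|>1$, let
$$G=I+|w|^{-2}\langle\,\cdot\,,w\rangle(w'-w).$$
Then $Gw=w'$ and $|G-I|\lesssim\eta$. As $T$ is bounded,
$$\partial s(x')=T'-w'\ox\vartheta=G\,(T-w\ox\vartheta)+O(\eta)
=G\,\partial s(x)+O(\eta).$$
In both cases $\nu(\partial s(x'))\lesssim\eta$.
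\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
There are three ways in which $\mathcal B_p$ can occur.

Suppose that $m(s,x)<\eta$ at a point $x\in B_p\setminus K'$. By \eqref{tail},
$m(\sigma',x)\lesssim\eta$. The function $m(\sigma',\cdot)$ is uniformly Lipschitz,
so it is $O(\eta)$ at some point of a fixed $\eta$-net of $B_p$. The net has
$O(\eta^{-(2n+2)})$ points. By Lemma \ref{ball} with $l=n+1$, this has probability
$O(\eta^{2n+4}\eta^{-(2n+2)})=O(\eta^2)$.

Suppose that $m_D(s,x)<\eta$ at a point $x\in B_p\cap C_1$. There $s=\sigma'$. We
argue in the same way with an $\eta$-net of $B_p\cap C_1$ and $l=n$. The
probability is $O(\eta^{2n+2}\eta^{-(2n+1)})=O(\eta)$.

Finally, suppose that $m(s,x)<\eta$ at a point $x\in B_p\cap\Lambda$. By Lemmas
\ref{test} and \ref{ball}, the latter with $s_0=u+\tau$, this has probability
$O(\eta^{2n+4}\eta^{-(2n+3)}(\log k)^2)=O(\eta(\log k)^2)$.
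\end{proof}

\subsection{Globalization.}
\begin{proof}[Proof of Proposition \ref{mainprop}]
The event $\mathcal B_p$ depends only on the coefficients $a_{p'}$ with
$d_k(p,p')\leq\log k+2$. It is therefore mutually independent of the events
$\mathcal B_{p'}$ with $d_k(p,p')>2\log k+4$. So in Lemma \ref{LLL} we may take
$\Delta\lesssim(\log k)^{2n+2}$. By Proposition \ref{local},
$$e\,\mathsf p\,(\Delta+1)\lesssim k^{-1/10}(\log k)^{2n+4},$$
which tends to zero. For large $k$, some choice of coefficients avoids all the
events $\mathcal B_p$, and the corresponding $\sigma$ is the required section.
\end{proof}

\section{Topology of the submanifolds and applications.}\label{topol}

\subsection{The Lefschetz theorem.}
Let $s=u+\sigma$ and $W$ be as in Subsection \ref{construction}, and put
$h=\log|s|^2$ on $M\setminus W$. By the index of a possibly degenerate critical
point we mean the largest dimension of a subspace on which the Hessian is
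negative definite. The next computation follows \cite{Do96,Au97,IMP00}. What has
to be added is the control of the unbounded term $u$.

\begin{lemma}\label{index}
The critical points of $h$, including any on $\partial M$, have index at least
$n-r+2$. Those of $h|_{C_1}$ have index at least $n-r+1$.
\end{lemma}
\begin{proof}
Let $x$ be the critical point. Let $V=T_xM$ in the first case and $V=D_x$ in the
second, and put $\mu=k^{-1/2}/\eta=k^{-2/5}$. Consider the form
$\gamma=\langle\nabla s,s\rangle/|s|^2$, with parts $\gamma'$ and $\gamma''$ of
types $(1,0)$ and $(0,1)$. Then
$$dh=2\operatorname{Re}\gamma,\qquad
d^ch:=-dh\circ J=2\operatorname{Im}\gamma-4\operatorname{Im}\gamma''.$$
Since $dh|_V=0$, we have $\gamma'=-\overline{\gamma''}$ on $V$. By \eqref{dbar},
\begin{equation}\label{crit}
\nu(\partial s|_V)\leq\big|\gamma'|_V\big|\,|s|\leq|\db s|
\lesssim k^{-1/2}(1+|s|).
\end{equation}
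Transversality now forces $|s(x)|\geq\eta$. Hence
$k^{-1/2}(1+|s|)\lesssim\mu|s|$ at $x$.

The complex subspace $H=\{v\in V:\partial_vs\in\C s\}$ has dimension at least
$\dim_\C V-r+1$. For a unit vector $v\in H$ we have $\partial_vs=\gamma'(v)s$, so
\begin{equation}\label{small}
|\nabla_vs|,\ |\nabla_{Jv}s|,\ |\db s|\ \lesssim\ \mu|s|.
\end{equation}
We claim that also
\begin{equation}\label{second}
|d^\nabla\db s(v,Jv)|\lesssim k^{-1/2}(1+|s|)\lesssim\mu|s|.
\end{equation}
The contribution of $\sigma$, and that of $u$ outside $K'$, are $O(k^{-1/2})$. If
$x\in K'$, we are in the first case, and \eqref{rho} and \eqref{crit} give
$k^{-1/2}\rho\lesssim1+|s|$. Therefore
$$|\nabla_{Jv}\zeta|\,|f|=|\nabla_v\zeta|\,|f|\leq
|\nabla_vs|+|\nabla_v\sigma|+\rho|\nabla f|\lesssim1+|s|.$$
Differentiating $\db u=\db f\ox\zeta$ and using \eqref{fbounds}, we obtain
$$|d^\nabla\db u(v,Jv)|\lesssim k^{-1/2}|\nabla_v\zeta|\,|f|+k^{-1}\rho
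\lesssim k^{-1/2}(1+|s|).$$
This proves \eqref{second}.

As $dh(v)=dh(Jv)=0$, every $E\ox L$-valued $1$-form $\psi$ satisfies
$$d\Big(\frac{\langle\psi,s\rangle}{|s|^2}\Big)(v,Jv)=
\frac{\langle d^\nabla\psi(v,Jv),s\rangle+\langle\psi(Jv),\nabla_vs\rangle
-\langle\psi(v),\nabla_{Jv}s\rangle}{|s|^2}.$$
Apply this to $\psi=\nabla s$ and to $\psi=\db s$. The curvature of $E\ox L$ is
$-ik\omega_b+O(k^{-1})$, so \eqref{small} and \eqref{second} give
$d\gamma(v,Jv)=-i+O(\mu)$ and $d\gamma''(v,Jv)=O(\mu)$. Thus
$dd^ch(v,Jv)=-2+O(\mu)$.

Let $Q$ be the Hessian at $x$ of $h$, or of $h|_{C_1}$ in the second case. In the
first case $dh_x=0$, so $Q(v)+Q(Jv)=dd^ch(v,Jv)$. In the second case the two sides
differ by $O(k^{-1/2}|dh|)$, because $\nabla J$ and the second fundamental form of
$C_1$ are $O(k^{-1/2})$. There $s=\sigma$, so $|dh|\lesssim1/\eta$ and the
difference is $O(\mu)$. In both cases $Q(v)+Q(Jv)<0$ for all nonzero $v\in H$. A
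real subspace $H'\subset H$ on which $Q\geq0$ must then satisfy $H'\cap JH'=0$. It
follows that the index is at least $\dim_\C H$.
\end{proof}

\begin{proof}[Proof of part (4) of Theorem \ref{main}]
The number $k$ is now fixed. Take a collar of $C_1$ with inward coordinate
$\ell\geq0$, so thin that $s$ restricts to a transverse section on each of its
levels. Let $\phi:(0,\infty)\to(-\infty,0]$ vanish for $\ell\geq1$ and have
derivative $\chi_0(\ell)e^{-\ell}/\ell$, where the cut-off $\chi_0$ is
nonincreasing. Then $\phi_j(\ell)=\phi(j\ell)$ tends to $-\infty$ as $\ell\to0$,
and
$$\phi_j'\geq0,\qquad\phi_j''\leq-j\phi_j'.$$
Put $h_j=h+\phi_j(\ell)$ on $M\setminus(W\cup C_1)$.

We claim that for large $j$ all critical points of $h_j$ have index at least
$n-r+2$. Otherwise, by Lemma \ref{index}, there are critical points $x_j$ of
smaller index which converge, along a subsequence, to a point $x\in C_1$. Each
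$x_j$ is critical for $h$ restricted to its level of $\ell$. This cannot happen
near $W$, by transversality. So $x\notin W$, and $x$ is critical for $h|_{C_1}$.
Moreover $\phi_j'(\ell(x_j))=-\partial_\ell h(x_j)$ converges to
$-\partial_\ell h(x)\geq0$. In product coordinates near $x$, the Hessian of $h_j$
is that of $h$ plus $\phi_j''\,d\ell^2$. There are two cases.

If $\partial_\ell h(x)=0$, then $x$ is critical for $h$. The Hessian of $h$ is then
negative on a fixed subspace of dimension $n-r+2$ at all points near $x$, and
adding $\phi_j''\,d\ell^2\leq0$ preserves this. If $\partial_\ell h(x)<0$, then
$\phi_j''(\ell(x_j))\to-\infty$. For large $j$ the Hessian of $h_j$ at $x_j$ is
then negative on the sum of $\R\partial_\ell$ and an $(n-r+1)$-dimensional
negative subspace for $h|_{C_1}$ at $x$. Both cases contradict the choice of
$x_j$, and the claim follows.

Fix such a $j$. The function $h_j$ tends to $-\infty$ at $W\cup C_1$ and has no
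critical points near this set. Near $C_0$ we have $\partial_th_j=-2k$, and
$\partial_t$ is normal to $C_0$. So the downward gradient points into $M$ along
$C_0$. A $C^2$-small perturbation near the compact critical set makes $h_j$ a
Morse function and keeps the bound on the indices. The points whose downward
trajectories converge to a critical point then form finitely many submanifolds of
codimension at least $n-r+2$, which stay away from $W\cup C_1$.

A disc of dimension at most $n-r+1$, mapped to $M$ with boundary in $W\cup C_1$,
can be moved off these submanifolds. The downward flow, slowed to zero near
$W\cup C_1$, then carries it into any given neighborhood of $W\cup C_1$. Some
neighborhood deformation retracts onto $W\cup C_1$, so $(M,W\cup C_1)$ is
$(n-r+1)$-connected. The same flow argument for $h|_{C_1}$ shows that
$(C_1,W\cap C_1)$ is $(n-r)$-connected. The statement on homology follows from
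excision and the exact sequence of the triple $(M,W\cup C_1,C_1)$.
\end{proof}

\subsection{Proofs of the corollaries.}
\begin{proof}[Proof of Corollary \ref{hats}]
The condition is necessary, since $W$ is an oriented null-homology of $\Gamma$
relative to $C_1$. Conversely, $\Gamma$ is the cooriented transverse zero set of a
section of a line bundle on $C_0$, whose Chern class is dual to $[\Gamma]$. The
coboundary of this class in
$$H^3(M,C_0;\Z)\cong H_{2n-1}(M,C_1;\Z)$$
is $\pm[\Gamma]$. If it vanishes, the line bundle extends to a bundle $E$ on $M$.
By the remark after Definition \ref{equation}, $\Gamma$ has an equation in
$E|_{C_0}$, and Theorem \ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{closed}]
Let $M$ be the closure of $X\setminus U$, with $C_0=\partial U$ and
$C_1=\emptyset$. Extend the Liouville field to both sides of $\partial U$.

(a) The submanifold $\Gamma=\partial W_0$ is contact, and its dual class extends
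to $M$. As in the previous proof, it has a hat $W\subset M$. Near $\partial U$ both
$W$ and $W_0$ consist of the Liouville trajectories through $\Gamma$. So
$\Sigma=W_0\cup W$ is smooth.

(b) The class $[\omega,\alpha]\in H^2(M,C_0;\R)=H^2(X,U;\R)$ maps to $[\omega]$,
because $\alpha$ extends to a primitive of $\omega$ on $U$. If $ke|_U=0$, then $ke$
lifts to a class $c\in H^2(X,U;\Z)$, and $c-k[\omega,\alpha]/2\pi$ comes from
$H^1(U;\R)$. Changing $c$ by the image of an element of $H^1(U;\Z)$, we make this
difference bounded independently of $k$. Then $2\pi c/k\in\mathcal U$ for large
$k$. Theorem \ref{main}, with $E$ the trivial line bundle, $f=1$ and
$\Gamma=\emptyset$, gives a closed symplectic hypersurface in $X\setminus U$ dual
to $ke$. By part (4) it meets every component of $X\setminus U$. So a Hamiltonian
isotopy supported in $X\setminus U$ makes it pass through $x$.
\end{proof}

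\begin{proof}[Proof of Corollary \ref{fermat}]
We use the K\"ahler case of Donaldson's theorem \cite[Proposition 32]{Do96},
applied to $\mathcal O(d)\to\mathbb{CP}^n$. It gives $\eta_0>0$ and, for all large
$d$, homogeneous polynomials $P_d$ of degree $d$ such that on the unit sphere
$$|P_d|\leq1,\qquad\max\big\{|P_d|,\ d^{-1/2}\big|dP_d|_D\big|_{\rm eucl}\big\}
\geq2\eta_0.$$

Let $M$ be the shell, $C_0$ its inner sphere and $C_1$ its outer sphere. Since
$H^2(C_0;\Z)=0$, there is an equation of $\Gamma$ in the trivial line bundle. Take
$k=2d$, and let $L$ be trivial with connection form
$\frac k4\sum(z_jd\bar z_j-\bar z_jdz_j)$. Choose
$\varrho<\varrho_1<\varrho_2<1$, with $K\subset\{|z|<\varrho_1\}$ and $J$ standard
on $|z|\geq\varrho_1$.

The section $P_d(z)e^{d(1-|z|^2)/2}$ is holomorphic on $\C^{n+1}$ for the standard
complex structure. Its norm is at most $(|z|e^{(1-|z|^2)/2})^d$. This is at most
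$1$ everywhere, and exponentially small on compact subsets of the open unit ball.
Let $\tau$ be the product of this section with a cut-off function equal to $0$ for
$|z|\leq\varrho_1$ and to $1$ for $|z|\geq\varrho_2$. Cauchy's estimates on balls
of radius $1$ for the rescaled euclidean metric show that $\tau$ has a uniform
bound. On $C_1$ we have $\nabla\tau|_D=dP_d|_D$, so $\tau$ is $\eta_0$-transverse
along $D$ there.

Apply Proposition \ref{mainprop} with $\epsilon=\eta_0/2$. As in Subsection
\ref{construction}, the zero set $W$ of $u+\tau+\sigma$ is symplectic and is the
cone over $\Gamma$ near $C_0$. On $C_1$ the sections $\tau+\theta\sigma$,
$0\leq\theta\leq1$, are all $\eta_0/2$-transverse along $D$. Their zero sets form
an isotopy of contact submanifolds from the link of $P_d$ to $W\cap C_1$. Finally,
the forms of degree $d$ which define smooth projective hypersurfaces make up a
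connected set, and all their links are contact submanifolds. This set contains
both $P_d$ and $z_0^d+\dots+z_n^d$.
\end{proof}

\end{document}
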